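\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\mathbf{R}\!\operatorname{Hom}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\DB}{\mathrm{DB}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\RGamma}{\mathbf{R}\Gamma}
\newcommand{\uO}{\underline{\Omega}^0}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bV}{\mathbf V}
\newcommand{\bZ}{\mathbf Z}
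\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[Derived invariance of Du Bois singularities]{Derived invariance of Du Bois singularities and log canonical thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Fourier--Mukai partner of a Cohen--Macaulay Du Bois projective variety is Du Bois. In particular, derived equivalences preserve Gorenstein semi-log canonical singularities. For smooth projective varieties, we show that they preserve the log canonical thresholds of pluricanonical and anti-pluricanonical divisors, and hence the property of being of Calabi--Yau type.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem about the derived category of a projective variety is to decide which classes of singularities it determines. Two projective varieties are \emph{Fourier--Mukai partners} if their derived categories are equivalent. Partners need not be birational, and an equivalence gives no map between their local rings. Conditions of a homological nature, such as being smooth, Gorenstein or Cohen--Macaulay, nevertheless pass to partners \cite{HLS}. The problem is harder for conditions defined by a resolution of singularities or by Frobenius. In positive characteristic, Krah and Vial proved that global $F$-regularity is a derived invariant of normal Gorenstein projective varieties \cite{KV}; for quasi-$F$-split heights see \cite{Mat}. Over $\bC$, Konovalov recently showed that the cdh-sheafification of Hochschild homology is a derived invariant, and applied this to mixed Hodge numbers in low dimension \cite{Kon}. To our knowledge, it has remained open whether Du Bois singularities or log canonical singularities are preserved, even for Gorenstein varieties. We settle this for Du Bois singularities of Cohen--Macaulay varieties, in every dimension.

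\begin{maintheorem}[Theorem \ref{thm:main}, Corollary \ref{cor:lc}]
Let $X$ and $Y$ be complex projective Fourier--Mukai partners. If $X$ is Cohen--Macaulay and Du Bois, then so is $Y$. If $X$ is Gorenstein and semi-log canonical, then so is $Y$.
\end{maintheorem}

The proof gives a categorical criterion. The tensor algebra of the dualizing sheaf depends only on the derived category, and it carries a distinguished Hochschild class. We show that $X$ is Du Bois exactly when this class survives in Konovalov's invariant. One implication rests on the theorem of Kov\'acs and Schwede that the local cohomology of $\cO_X$ surjects onto that of the Du Bois complex \cite{KS}. The other rests on an injectivity statement for the top cohomology of an arbitrary coherent sheaf, Lemma \ref{lem:survive}.

The method also applies to singularities of pairs. For a smooth projective variety $X$, put $R_X=\bigoplus_{i\in\bZ}H^0(X,\omega_X^i)$. The canonical and anticanonical rings are derived invariants by Orlov \cite{Orl}, and Toda showed that corresponding pluricanonical divisors are again derived equivalent \cite{Tod}. When $K_X$ or $-K_X$ is big, Kawamata proved that partners are $K$-equivalent \cite{Kaw}, so that corresponding divisors can be compared on a common resolution. We compare them with no hypothesis on $K_X$.

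\begin{maintheorem}[Theorem \ref{thm:mult}]
Let $X$ and $Y$ be smooth complex projective Fourier--Mukai partners. There is an isomorphism of graded algebras $\rho\colon R_X\to R_Y$ such that
$$
\rho\big(H^0(X,\omega_X^j\otimes\cJ(c\cdot\operatorname{div}s))\big)=H^0\big(Y,\omega_Y^j\otimes\cJ(c\cdot\operatorname{div}\rho(s))\big)
$$
for all nonzero homogeneous $s\in R_X$, all $j\in\bZ$ and all $c\ge0$. In particular, $\operatorname{div}s$ and $\operatorname{div}\rho(s)$ have the same log canonical threshold.
\end{maintheorem}

Here $\cJ$ denotes the multiplier ideal. Recall that $X$ is \emph{of Calabi--Yau type} if there is an effective $\bQ$-divisor $\Delta$ such that $(X,\Delta)$ is log canonical and $K_X+\Delta\sim_\bQ0$.

\begin{maintheorem}[Corollary \ref{cor:CY}]
Being of Calabi--Yau type is a derived invariant of smooth complex projective varieties.
\end{maintheorem}

Konovalov's theorem, recalled as Theorem \ref{thm:Kon}, is essential to all three results. We also borrow three ideas. Reading off top coherent cohomology from the lowest degree of a Hochschild-type invariant appears in work of Antieau and Bragg \cite{AB}. Tensor algebras of intrinsic bimodules appear in Keller's Calabi--Yau completions \cite{Kel}. Lifting equivalences to canonical covers goes back to Bridgeland and Maciocia \cite{BM}.

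\medskip
\noindent\emph{Conventions:} Schemes are separated and of finite type over $\bC$. A variety is a reduced connected scheme, not necessarily irreducible. Derived categories carry their $\bC$-linear enhancements, and $(-)^\vee$ denotes the $\bC$-linear dual.

\section{Preliminaries and notation}

\subsection{Derived categories and bimodules}\label{sub:bimod}

Write $\bD(X)$ for the derived category of quasi-coherent sheaves on $X$, and $\cC_X=\Perf(X)$ for its subcategory of compact objects. Projective varieties $X$ and $Y$ are Fourier--Mukai partners if there is a $\bC$-linear equivalence $\Phi\colon\cC_X\to\cC_Y$. Such a $\Phi$ extends to an equivalence $\bD(X)\to\bD(Y)$ which identifies the bounded derived categories of coherent sheaves. Conversely, if the latter are equivalent as $\bC$-linear triangulated categories, then $X$ and $Y$ are partners; see \cite[Prop.~2.1]{Kon}.

Let $\cE_X$ be the monoidal $\infty$-category of $\cC_X$-bimodules. It is the category of $\bC$-linear colimit-preserving endofunctors of $\bD(X)$, and taking kernels identifies it with $\bD(X\times X)$ \cite{Toe}. The functor $\bD(X)\to\cE_X$ sending $F$ to $F\otimes^{\mathbf L}-$ is monoidal and preserves colimits. We use it to regard sheaves as bimodules. On kernels it is pushforward along the diagonal. Hence, for quasi-coherent sheaves $F$ and $F'$, the space of maps $F\to F'$ in $\cE_X$ is discrete and equals $\Hom_X(F,F')$.

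The \emph{dual bimodule} $\cC_X^*$ is given by $(E,E')\mapsto\RHom(E',E)^\vee$. When $X$ is projective, Grothendieck duality identifies $\cC_X^*$ with the dualizing complex $\omega_X^\bullet$. Conjugation by $\Phi$ is therefore a monoidal equivalence
$$
\Psi\colon\cE_X\to\cE_Y\qquad\text{with}\qquad\Psi(\omega_X^\bullet)\cong\omega_Y^\bullet.
$$
The next lemma is known \cite{HLS}. We include a short proof.

\begin{lemma}\label{lem:CM}
Let $X$ and $Y$ be projective Fourier--Mukai partners, with $X$ Cohen--Macaulay of dimension $n$. Then $Y$ is Cohen--Macaulay of dimension $n$, and $\Psi(\omega_X)\cong\omega_Y$. If $X$ is Gorenstein, so is $Y$.
\end{lemma}

\begin{proof}
Let $y\in Y$ be a closed point and let $b_i$ be the Bass numbers of $\cO_{Y,y}$. Then $\omega_Y^\bullet\otimes^{\mathbf L}\bC(y)\cong\bigoplus_i\bC(y)[i]^{b_i}$. So the bounded coherent complex $E=\Phi^{-1}(\bC(y))$ satisfies
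$$
\omega_X[n]\otimes^{\mathbf L}E\cong\bigoplus_iE[i]^{b_i}.
$$
By Nakayama's lemma, $\omega_X\otimes^{\mathbf L}E$ and $E$ have their highest nonzero cohomology in the same degree. Thus the least $i$ with $b_i\neq0$ is $n$, that is, $\cO_{Y,y}$ has depth $n$. Taking smooth points $y$ shows that every component of $Y$ has dimension $n$. This proves the first assertion. If $X$ is Gorenstein, then $\omega_X^\bullet$ and hence $\omega_Y^\bullet$ are invertible bimodules. So $\omega_Y^\bullet\otimes^{\mathbf L}\bC(y)$ is indecomposable, and $Y$ is Gorenstein.
\end{proof}

\subsection{The Du Bois complex}

We refer to \cite[Ch.~6]{Kol} and \cite{HJ} for this material. For a scheme $Z$, let $\uO_Z$ be the zeroth graded piece of the Du Bois complex. One says that $Z$ is \emph{Du Bois} if $\cO_Z\to\uO_Z$ is a quasi-isomorphism. Put
$$
C(Z)=\RGamma(Z,\uO_Z)=\RGamma_{\mathrm{cdh}}(Z,\cO).
$$
This complex depends only on $Z_{\mathrm{red}}$. For $Z'\subseteq Z$ closed, let $C(Z,Z')$ be the fiber of $C(Z)\to C(Z')$. We use the following standard facts.

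\begin{enumerate}
\item[(C1)] If $f\colon\widetilde Z\to Z$ is proper and is an isomorphism over $Z\smallsetminus Z'$, then $C(Z,Z')\cong C(\widetilde Z,f^{-1}Z')$.
\item[(C2)] If $Z$ and $Z'$ are Du Bois, then $C(Z,Z')\cong\RGamma(Z,\cI_{Z'})$. This applies when $Z'$ is a reduced divisor and $(Z,Z')$ is log canonical \cite[Thm.~1.4]{KK}.
\item[(C3)] The formation of $\uO$ commutes with smooth pullback.
\end{enumerate}

The following injectivity theorem is the local dual of the surjectivity of the maps $H^i_x(\cO_X)\to H^i_x(\uO_X)$.

\begin{theorem}[{\cite[Thm.~3.3]{KS}}]\label{thm:KS}
For a variety $X$, the natural map $\mathbf R\mathcal Hom(\uO_X,\omega_X^\bullet)\to\omega_X^\bullet$ is injective on all cohomology sheaves.
\end{theorem}

\subsection{Hochschild homology}

All Hochschild homology is taken over $\bC$, and $\HH_{-j}$ is the cohomology in degree $j$ of the Hochschild complex. For a bimodule $M$ over a category $\cC$, we write $\HH(\cC;M)=M\otimes^{\mathbf L}_{\cC^e}\cC$. For each object $E$, the chains of length zero give a map $\RHom(E,M(E))\to\HH(\cC;M)$, denoted $u\mapsto[u]$.

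\begin{theorem}[{\cite[Thm.~1.2]{Kon}}]\label{thm:Kon}
There is a functor $\HH^{\DB}$ from small idempotent-complete $\bC$-linear stable categories to complexes of vector spaces, with a natural transformation $\HH\to\HH^{\DB}$, such that on schemes
$$
\HH(\Perf(Z))\to\HH^{\DB}(\Perf(Z))
$$
is the map from Hochschild homology to its cdh-sheafification.
\end{theorem}

\begin{lemma}\label{lem:retract}
Let $Z$ be a scheme and $\beta\in H^j(Z,\cO_Z)=\Hom(\cO_Z,\cO_Z[j])$. Then $[\beta]$ maps to zero in $\HH^{\DB}_{-j}(\Perf(Z))$ if and only if $\beta$ maps to zero in $H^jC(Z)$.
\end{lemma}

\begin{proof}
For a commutative algebra $A$, the composition $A\to\HH(A)\to\HH_0(A)=A$ is the identity. By Zariski descent, $\beta\mapsto[\beta]$ exhibits the presheaf $\RGamma(-,\cO)$ as a retract of $\HH(\Perf(-))$. Passing to cdh-sheafifications, the induced map $C(Z)\to\HH^{\DB}(\Perf(Z))$ is split injective.
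\end{proof}

\section{Proof of the main theorem}

Throughout this section $X$ is a projective Cohen--Macaulay variety of dimension $n$, and $\cC=\cC_X$.

Let $B$ be an associative algebra in $\cE_X$, that is, a monad on $\bD(X)$. Write $\cC_B$ for the category of compact $B$-modules in $\bD(X)$. The free module functor $\iota\colon\cC\to\cC_B$ satisfies $\RHom(\iota E,\iota E')=\RHom(E,B(E'))$. It therefore induces a map $\HH(\cC;B)\to\HH(\cC_B)$, natural in $B$. If $B$ is a commutative $\cO_X$-algebra of finite type, then $\cC_B=\Perf(\Spec_XB)$ and $\iota$ is pullback.

\begin{definition}\label{def:N}
For a map of bimodules $M\to B$, let $N(M,B)$ be the kernel of the composition
$$
\HH_{-n}(\cC;M)\to\HH_{-n}(\cC;B)\to\HH_{-n}(\cC_B)\to\HH^{\DB}_{-n}(\cC_B).
$$
\end{definition}

A bimodule map $M\to M'$ and a compatible algebra map $B\to B'$ carry $N(M,B)$ into $N(M',B')$. Moreover, the definition refers only to $\cC$ and $n$. So an equivalence $\Phi\colon\cC_X\to\cC_Y$ identifies $N(M,B)$ with $N(\Psi M,\Psi B)$. We begin by computing these subspaces when $B$ is commutative.

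\begin{lemma}\label{lem:compute}
Let $M$ be a bimodule and $F$ a coherent sheaf on $X$.
\begin{enumerate}
\item There is a natural isomorphism
$$\HH_{-n}(\cC;M)^\vee\cong\Hom_{\cE_X}(M,\cC^*[-n])=\Hom_{\cE_X}(M,\omega_X).$$
\item The map $H^n(X,F)\to\HH_{-n}(\cC;F)$, $\beta\mapsto[\beta]$, is an isomorphism, under which the pairing in $(1)$ is the Serre pairing.
\item If $B$ is a commutative $\cO_X$-algebra of finite type and $F\to B$ is $\cO_X$-linear, then under this isomorphism
$$
N(F,B)=\ker\big(H^n(X,F)\to H^nC(\Spec_XB)\big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the adjunction $(M\otimes^{\mathbf L}_{\cC^e}\cC)^\vee\cong\RHom_{\cC^e}(M,\cC^*)$. Under it, a map $\sigma\colon M\to\cC^*[-n]$ pairs with a class $[u]$ by evaluating the functional $\sigma(u)\in\Hom(E,E)^\vee$ at $\mathrm{id}_E$. For $M=F$ and $E=\cO_X$, this is the trace of $\sigma(u)\in H^n(X,\omega_X)$. So the dual of the map in (2) is the Serre duality isomorphism $\Hom_X(F,\omega_X)\to H^n(X,F)^\vee$, which proves (2).

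For (3), put $Z=\Spec_XB$. The image of $[\beta]$ in $\HH_{-n}(\Perf(Z))$ is the class of the image of $\beta$ in $H^n(Z,\cO_Z)$. Now apply Lemma \ref{lem:retract}.
\end{proof}

For a coherent sheaf $F$, put $\bV(F)=\Spec_X\Sym F$. If $F$ is not locally free, then $\bV(F)$ need not be Du Bois, even when $X$ is. The next lemma shows that the top cohomology of $F$ is unaffected by this.

\begin{lemma}\label{lem:survive}
If $X$ is Du Bois, then $H^n(X,F)\to H^nC(\bV(F))$ is injective for every coherent sheaf $F$.
\end{lemma}

\begin{proof}
Choose a presentation $V_1\to V_0\to F\to0$ by vector bundles. For a projective $X$-scheme $S$, denote pullback to $S$ by a subscript. There is a commutative square
\begin{equation}\label{eq:square}
\begin{CD}
\bV(F_S) @>>> \bV(V_{0,S})\\
@VVV @VVV\\
S @>>> \bV(V_{1,S})
\end{CD}
\end{equation}
whose rows are closed immersions, the lower one being the zero section. Scaling the fibers by $2$ is an automorphism of this square. It makes all complexes below into modules over a polynomial ring $\bC[z]$, with $z$ acting on $\Sym^i$ by $2^i$. Let $(-)_{(1)}$ denote localization at the maximal ideal $(z-2)$. This functor is exact, and on a symmetric algebra it picks out the part of degree one. Put
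$$
Q(S)=\operatorname{Cone}\big(C(\bV(V_{1,S}),S)\to C(\bV(V_{0,S}),\bV(F_S))\big)_{(1)}.
$$

We claim that $H^jQ(S)=0$ for $j\ge d=\dim S$. We use induction on $d$, starting with the empty scheme, and we may assume that $S$ is reduced. Choose a nowhere dense closed subset $\Sigma\subset S$ outside of which $S$ is smooth and $F_S$ is locally free. By flattening and resolution of singularities, there is a projective morphism $W\to S$ with the following properties:
\begin{itemize}
\item it is an isomorphism over $S\smallsetminus\Sigma$, and $W$ is smooth;
\item the reduced preimage $E$ of $\Sigma$ is a simple normal crossing divisor;
\item the sheaf $G=F_W/\text{torsion}$ is locally free.
\end{itemize}

The fiber $Q(S,\Sigma)$ of $Q(S)\to Q(\Sigma)$ is computed from the four corners of \eqref{eq:square}, each taken relative to its part over $\Sigma$. By (C1), we may replace these corners by $\bV(G)$, $\bV(V_{0,W})$, $W$ and $\bV(V_{1,W})$, each taken relative to its part over $E$. These are simple normal crossing pairs. By (C2), their contributions after localization are the complexes $\RGamma(W,-)$ of the sheaves
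$$
G(-E),\qquad V_{0,W}(-E),\qquad 0,\qquad V_{1,W}(-E).
$$
Thus, with $K=\ker(V_{0,W}\to G)$,
$$
Q(S,\Sigma)\cong\RGamma\big(W,[V_{1,W}\to K]\otimes\cO_W(-E)\big),
$$
where $K$ is in degree $0$. The map $V_{1,W}\to K$ is surjective outside $E$. So the two-term complex has $\mathcal H^0$ supported in dimension at most $d-1$, and $\mathcal H^{-1}$ supported in dimension at most $d$. Hence $H^jQ(S,\Sigma)=0$ for $j\ge d$. The same vanishing holds for $Q(\Sigma)$ by induction, and the claim follows.

Now take $S=X$. Since $X$ is Du Bois, (C3) gives $C(\bV(V_i))_{(1)}=\RGamma(X,V_i)$. Also $C(X)_{(1)}=0$. By the claim, $H^n(X,V_1)$ surjects onto $H^nC(\bV(V_0),\bV(F))_{(1)}$. Therefore the sequence
$$
H^n(X,V_1)\to H^n(X,V_0)\to H^nC(\bV(F))_{(1)}
$$
is exact. As $H^n(X,-)$ is right exact, the cokernel of the first map is $H^n(X,F)$. So $H^n(X,F)$ injects into the localization of $H^nC(\bV(F))$, and hence into $H^nC(\bV(F))$.
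\end{proof}

The converse holds, and line bundles suffice to test it.

\begin{lemma}\label{lem:die}
If $X$ is not Du Bois, then there is a line bundle $L$ such that $H^n(X,L)\to H^nC(\bV(L))$ is not injective.
\end{lemma}

\begin{proof}
Since $X$ is Cohen--Macaulay, Theorem \ref{thm:KS} shows that
$$\mathbf R\mathcal Hom(\uO_X,\omega_X^\bullet)\cong\omega'[n]$$
for a subsheaf $\omega'\subseteq\omega_X$. As $X$ is not Du Bois, biduality gives $\omega'\ne\omega_X$. Choose $L$ so that $\omega_X\otimes L^{-1}$ is globally generated. Then
$$H^0(X,\omega'\otimes L^{-1})\to H^0(X,\omega_X\otimes L^{-1})$$
is not surjective. Its dual $H^n(X,L)\to H^n(X,L\otimes\uO_X)$ is therefore not injective. By (C3), we have $C(\bV(L))=\bigoplus_{i\ge0}\RGamma(X,L^i\otimes\uO_X)$, and the lemma follows.
\end{proof}

An equivalence need not send the bimodule $L$ to a line bundle. We also have no control over the image of $\Sym\omega_X$ when $X$ is not Gorenstein. We avoid both problems by using the free associative algebra $T(M)=\bigoplus_{i\ge0}M^{\otimes i}$ on a bimodule $M$, formed in $\cE_X$. Every bimodule map from $M$ to an algebra $B$ extends to an algebra map $T(M)\to B$ \cite[\S4.1.1]{Lur}. For a line bundle $L$, we have $T(L)=\Sym L$.

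\begin{theorem}\label{thm:criterion}
A projective Cohen--Macaulay variety $X$ is Du Bois if and only if $N(\omega_X,T(\omega_X))=0$.
\end{theorem}

\begin{proof}
Suppose that $X$ is Du Bois. The algebra map $T(\omega_X)\to\Sym\omega_X$ gives an inclusion
$$
N(\omega_X,T(\omega_X))\subseteq N(\omega_X,\Sym\omega_X).
$$
The right side is zero by Lemmas \ref{lem:compute}(3) and \ref{lem:survive}.

Suppose that $X$ is not Du Bois. By Lemmas \ref{lem:die} and \ref{lem:compute}(3), there are a line bundle $L$ and a nonzero class $\beta\in H^n(X,L)$ with $[\beta]\in N(L,T(L))$. Serre duality gives $\sigma\colon L\to\omega_X$ with $\sigma(\beta)\ne0$ in $H^n(X,\omega_X)$. The algebra map $T(\sigma)$ shows that $[\sigma(\beta)]$ lies in $N(\omega_X,T(\omega_X))$. This class is nonzero by Lemma \ref{lem:compute}(2).
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be projective Fourier--Mukai partners. If $X$ is Cohen--Macaulay and Du Bois, then so is $Y$.
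\end{theorem}

\begin{proof}
By Lemma \ref{lem:CM}, $Y$ is Cohen--Macaulay of the same dimension, and $\Psi(\omega_X)\cong\omega_Y$. The monoidal equivalence $\Psi$ preserves free algebras, so
$$N(\omega_X,T(\omega_X))\cong N(\omega_Y,T(\omega_Y)).$$
Apply Theorem \ref{thm:criterion} to $X$ and to $Y$.
\end{proof}

\begin{remark}
When $\omega_X\cong\cO_X$, one can take $L=\cO_X$ in Lemma \ref{lem:die}, and the theorem follows by applying \cite{Kon} to $\Perf(X)$ itself. In general $H^n(X,\cO_X)$ may vanish, which is why we pass to $T(\omega_X)$. The Cohen--Macaulay hypothesis ensures that a failure of the Du Bois condition is visible in degree $n$. We do not know whether this hypothesis can be removed.
\end{remark}

\section{Applications}

We first draw the consequence for log canonical singularities. We then apply Definition \ref{def:N} to cyclic covers, in order to treat pairs.

\subsection{Log canonical singularities}

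\begin{corollary}\label{cor:lc}
Let $X$ and $Y$ be projective Fourier--Mukai partners, with $X$ Gorenstein. Then $X$ is semi-log canonical if and only if $Y$ is. If both are normal, then $X$ is log canonical if and only if $Y$ is.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:CM}, $Y$ is Gorenstein. Semi-log canonical varieties are Du Bois by \cite{KK} and \cite[Cor.~6.32]{Kol}. Gorenstein Du Bois varieties are semi-log canonical by \cite[Thm.~4.2]{Doh}, which extends the normal case in \cite{Kov}. Now apply Theorem \ref{thm:main}.
\end{proof}

\subsection{Multiplier ideals}

From now on, $X$ and $Y$ are smooth projective varieties of dimension $n$. Let $0\ne s\in H^0(X,\omega_X^d)$, where $d\in\bZ$, and put $D=\operatorname{div}s$. For $m\geq2$, consider the $\cO_X$-algebra
$$
B_{s,m}=\Big(\bigoplus_{i\in\bZ}\omega_X^i\Big)[t]\big/(t^m-s)=\bigoplus_{i\in\bZ}\ \bigoplus_{a=0}^{m-1}\omega_X^i\,t^a.
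$$

\begin{lemma}\label{lem:transport}
An equivalence $\Phi\colon\cC_X\to\cC_Y$ gives isomorphisms $\Psi(\omega_X^i)\cong\omega_Y^i$ and an isomorphism of graded algebras $\rho\colon R_X\to R_Y$. Summand by summand, these induce isomorphisms of algebras $\Psi(B_{s,m})\cong B_{\rho(s),m}$ for all $s$ and $m$.
\end{lemma}

\begin{proof}
Let $\cA_X\subset\cE_X$ be the full monoidal subcategory of direct sums of powers of $\omega_X$. By \S\ref{sub:bimod}, its mapping spaces are discrete, and it is the ordinary monoidal category of such sheaves. In particular, an algebra in $\cA_X$ is just an associative $\cO_X$-algebra, with no higher coherence data.

By Lemma \ref{lem:CM}, $\Psi$ restricts to a $\bC$-linear monoidal equivalence $\cA_X\to\cA_Y$. Fix an isomorphism $\Psi(\omega_X)\cong\omega_Y$. Its tensor powers are isomorphisms $\Psi(\omega_X^i)\cong\omega_Y^i$ for $i\in\bZ$, compatible with the identifications $\omega^i\otimes\omega^{i'}=\omega^{i+i'}$. Define $\rho$ by applying $\Psi$ to $\Hom(\cO_X,\omega_X^i)$. Multiplication of sections is the tensor product of morphisms, so $\rho$ is an algebra isomorphism. For the same reason, $\Psi$ sends multiplication by a section $r$, as a map between two powers of $\omega_X$, to multiplication by $\rho(r)$.

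The product of the summands $\omega_X^it^a$ and $\omega_X^{i'}t^{a'}$ of $B_{s,m}$ is the identification $\omega_X^i\otimes\omega_X^{i'}=\omega_X^{i+i'}$, followed by multiplication by $s$ when $a+a'\ge m$. The functor $\Psi$ sends this to the same rule with $\rho(s)$ in place of $s$.
\end{proof}

The next computation uses the standard description of the eigensheaves of a cyclic cover; see \cite[\S3]{EV}.

\begin{lemma}\label{lem:mult}
Let $0<a<m$, put $\gamma=a/m$, and let $j\in\bZ$. Embed $\omega_X^{1-j}$ in $B_{s,m}$ as the summand $\omega_X^{1-j}t^a$. Then the annihilator of $N(\omega_X^{1-j},B_{s,m})$ in
$$\HH_{-n}(\cC_X;\omega_X^{1-j})^\vee=H^0(X,\omega_X^j)$$
is $H^0(X,\omega_X^j\otimes\cJ((\gamma-\epsilon)D))$, where $0<\epsilon\ll1$.
\end{lemma}

\begin{proof}
Let $P=\Spec_X\bigoplus_{i\in\bZ}\omega_X^i$. This is a $\mathbf G_m$-torsor over $X$ on which $s$ is a regular function. The scheme $Z=\Spec_XB_{s,m}$ is the cyclic cover $t^m=s$ of $P$. The group $\mu_m$ acts on $Z$ by scaling $t$. It acts trivially on $Z_0=\{t=0\}$, whose underlying set is the preimage of $D$.

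Choose a log resolution $f\colon W\to X$ of $D$ which is an isomorphism outside $D$. Write $f^*D=\sum d_lE_l$ with $d_l>0$, and put $E=\sum E_l$. Let $\widetilde Z$ be the normalization of $Z\times_XW$, and let $\widetilde E\subset\widetilde Z$ be the reduced preimage of $E$. The finite map $\widetilde Z\to P\times_XW$ is \'etale outside $E$, so $(\widetilde Z,\widetilde E)$ is log canonical. The proper map $\widetilde Z\to Z$ is an isomorphism outside $Z_0$. By (C1) and (C2), there is a $\mu_m$-equivariant exact sequence
$$
H^{n-1}C(Z_0)\to H^n(\widetilde Z,\cI_{\widetilde E})\to H^nC(Z).
$$
The action on the first term is trivial. So the second map is injective on the eigenspace of the nontrivial character $\chi$ by which $\mu_m$ acts on $t^a$.

Let $g$ be a rational section of $f^*\omega_X^i$. The function $gt^a$ vanishes along the divisors of $\widetilde Z$ over $E_l$ exactly when $\operatorname{ord}_{E_l}(g)+\gamma d_l>0$. Hence the $\chi$-part of the direct image of $\cI_{\widetilde E}$ on $W$ is $\bigoplus_if^*\omega_X^i\otimes\cO_W(A)$, where
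$$
A=\sum_l(\lceil\gamma d_l\rceil-1)E_l=\lfloor(\gamma-\epsilon)f^*D\rfloor.
$$
The summand $\omega_X^{1-j}t^a$ lies in the ideal of $Z_0$. So the map from its cohomology to $H^nC(Z)$ factors through pullback to $H^n(\widetilde Z,\cI_{\widetilde E})$. Lemma \ref{lem:compute}(3) now gives
$$
N(\omega_X^{1-j},B_{s,m})=\ker\big(H^n(X,\omega_X^{1-j})\to H^n(W,f^*\omega_X^{1-j}\otimes\cO_W(A))\big).
$$
The Serre dual of this map is the inclusion
$$
H^0\big(W,f^*\omega_X^j\otimes\cO_W(K_{W/X}-A)\big)\hookrightarrow H^0(X,\omega_X^j).
$$
Its image is the required annihilator, and $f_*\cO_W(K_{W/X}-A)=\cJ((\gamma-\epsilon)D)$ by definition.
\end{proof}

\begin{theorem}\label{thm:mult}
Let $X$ and $Y$ be smooth projective Fourier--Mukai partners, and let $\rho\colon R_X\to R_Y$ be as in Lemma \ref{lem:transport}. Let $s\in R_X$ be nonzero and homogeneous of degree $d$, and put $D=\operatorname{div}s$ and $D'=\operatorname{div}\rho(s)$. For all $j\in\bZ$ and all real $c\ge0$,
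$$
\rho\big(H^0(X,\omega_X^j\otimes\cJ(cD))\big)=H^0(Y,\omega_Y^j\otimes\cJ(cD')).
$$
In particular, $\lct(X,D)=\lct(Y,D')$.
\end{theorem}

\begin{proof}
Suppose first that $c<1$. Choose a rational number $\gamma=a/m$ with $c<\gamma<1$ such that neither $D$ nor $D'$ has a jumping number in $(c,\gamma]$. By Lemma \ref{lem:transport}, the isomorphism
$$
\HH_{-n}(\cC_X;\omega_X^{1-j})\cong\HH_{-n}(\cC_Y;\omega_Y^{1-j})
$$
induced by $\Phi$ identifies $N(\omega_X^{1-j},B_{s,m})$ with $N(\omega_Y^{1-j},B_{\rho(s),m})$. The duality of Lemma \ref{lem:compute}(1) is intrinsic to the category. So the induced isomorphism of dual spaces is, up to a nonzero scalar, the map
$$
\Psi\colon\Hom(\omega_X^{1-j},\omega_X)\to\Hom(\omega_Y^{1-j},\omega_Y),
$$
which is $\rho$ in degree $j$. Thus $\rho$ matches the two annihilators in Lemma \ref{lem:mult}. By the choice of $\gamma$, these are the two spaces in the statement.

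For $c\ge1$ we have $\cJ(cD)=\cJ((c-1)D)\otimes\cO_X(-D)$. Hence
$$
H^0(X,\omega_X^j\otimes\cJ(cD))=s\cdot H^0(X,\omega_X^{j-d}\otimes\cJ((c-1)D)),
$$
and similarly on $Y$. Since $\rho$ is multiplicative, the equality follows by induction on $\lfloor c\rfloor$.

Finally, take $j=0$. An ideal sheaf is trivial exactly when it contains the global section $1$. So $\cJ(cD)=\cO_X$ if and only if $\cJ(cD')=\cO_Y$, and the log canonical thresholds agree.
\end{proof}

\subsection{Varieties of Calabi--Yau type}

For $m\geq1$, an \emph{$m$-complement} of $X$ is a $\bQ$-divisor $\Delta=\frac1mD$ with $D\in|-mK_X|$ such that $(X,\Delta)$ is log canonical. Thus $X$ is of Calabi--Yau type exactly when it has an $m$-complement for some $m$.

\begin{corollary}\label{cor:CY}
Let $X$ and $Y$ be smooth projective Fourier--Mukai partners. For each $m\ge1$, there is a projective isomorphism $|-mK_X|\cong|-mK_Y|$ which matches $m$-complements with $m$-complements, and klt $m$-complements with klt $m$-complements. In particular, $X$ is of Calabi--Yau type if and only if $Y$ is.
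\end{corollary}

\begin{proof}
Use $\rho$ in degree $-m$. The pair $(X,\frac1mD)$ is log canonical if and only if $\lct(X,D)\ge\frac1m$, and it is klt if and only if the inequality is strict. Apply Theorem \ref{thm:mult}.
\end{proof}

\end{document}
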